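# The ball multiplier problem and the Bochner–Riesz critical index for free and hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fourier projections onto word-length balls of a nonabelian free group are not uniformly bounded on noncommutative $L_p$ for any $p\ne2$. This solves the free ball multiplier problem. More generally, for every non-elementary hyperbolic group and every $p$, we show that the critical index for Bochner–Riesz summability is $\max\{|\frac12-\frac1p|,\,3|\frac12-\frac1p|-\frac12\}$. The same exponent gives the exact growth of the completely bounded projection constants of free chaos.

## 1. Introduction

Throughout, $\Gamma$ is either a non-elementary hyperbolic group, with the word length $|\cdot|$ of any finite symmetric generating set, or the free group $\mathbb F_\infty$. The notation $\mathbb F_r$ always refers to the length given by a free basis.

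Let $\mathcal L\Gamma$ be the group von Neumann algebra, with trace $\tau$. For a function $\phi$ on $[0,\infty)$ put $T_\phi\lambda(g)=\phi(|g|)\lambda(g)$. We study
$$P_d=T_{1_{\{d\}}},\qquad S_d=T_{1_{[0,d]}},\qquad B_R^\delta\lambda(g)=\Big(1-\frac{|g|^2}{R^2}\Big)_+^\delta\lambda(g),$$
where $B_R^0=S_{\lfloor R\rfloor}$. Write $\|T\|_{p\to p}$ for the norm on $L_p(\mathcal L\Gamma)$. Write $\|T\|_{cb,p}$ for the supremum over $k$ of the norms of $\mathrm{id}\otimes T$ on $L_p(M_k\otimes\mathcal L\Gamma)$.

### Previous results

Ricard and Xu [RX] proved that the projection onto words of length $d$ in a reduced free product has norm at most $4d$. This is a basic tool in the Rosenthal and Khintchine inequalities for free chaos of Junge, Parcet and Xu [JPX, Theorem 2.1]. Ozawa [O] proved a linear bound for hyperbolic groups. Interpolation with $L_2$ gives $O(d^{|1-2/p|})$. Likewise, the work of Mei and de la Salle [MS] gives uniform boundedness of $B_R^\delta$ for $\delta>|1-2/p|$.

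The *free ball multiplier problem* asks for which $p$ one has $\sup_d\|S_d\|_{p\to p}<\infty$ on $\mathbb F_r$. It goes back to the question of Junge, Nielsen, Ruan and Xu [JNRX] whether the group elements, ordered by length, form a Schauder basis of $L_p$. Using radial functions, Kuhn [K] and Bożejko and Fendler [BF] gave a negative answer for $p\notin[3/2,3]$. The answer is also negative at the two endpoints (Ricard; see [G+]).

The range $3/2<p<3$ is stated as open in [GPPW] and [G+], and those papers show that the natural tests cannot produce a counterexample there. In this range the $S_d$ are uniformly bounded on radial functions, and even on mixed radial–angular spaces [G+]. The associated Schur multipliers are uniformly completely bounded for all $1<p<\infty$ [GPPW]. Negative results for every $p\neq2$ were known for other symbols: balls of deformed lengths [G+], and oscillating symbols such as $i^{|g|}1_{|g|\le d}$ ([A], following [GPPW]).

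### New results

Put
$$\sigma(p)=\max\Big\{\Big|\frac12-\frac1p\Big|,\ 3\Big|\frac12-\frac1p\Big|-\frac12\Big\}.$$
Thus $\sigma(p)=\frac12-\frac1p$ for $2\le p\le4$, and $\sigma(p)=1-\frac3p$ for $p\ge4$.

**Theorem A (ball multipliers).** *For every $p\in[1,\infty]$ with $p\ne2$, we have $\|S_d\|_{p\to p}\to\infty$ as $d\to\infty$.*

In particular, some $x\in L_p(\mathcal L\Gamma)$ has unbounded partial sums $S_dx$, and no enumeration of $\Gamma$ by increasing length is a Schauder basis. Theorem A is the case $\delta=0$ of the next result.

**Theorem B (Bochner–Riesz means).** *Let $p\in[1,\infty]$, $p\neq2$, and $\delta\ge0$.*

1. *If $\delta>\sigma(p)$, then $\sup_R\|B_R^\delta\|_{cb,p}<\infty$. Hence, for $p<\infty$, $B_R^\delta x\to x$ for every $x\in L_p(\mathcal L\Gamma)$.*
2. *If $\delta<\sigma(p)$, then $\|B_R^\delta\|_{p\to p}\to\infty$ as $R\to\infty$. The same holds for $\delta=\sigma(p)$ when $p\notin(4/3,4)$.*

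**Theorem C (projection constants).** *Let $1\le p\le\infty$ and $d\ge1$.*

1. *On $\mathbb F_r$, $2\le r\le\infty$, we have $\|P_d\|_{cb,p}\asymp\|S_d\|_{cb,p}\asymp d^{\sigma(p)}$, with constants depending only on $p$.*
2. *In every tracial reduced amalgamated free product, the projection $\Pi_d$ onto homogeneous polynomials of degree $d$ satisfies $\|\Pi_d\|_{cb,p}\le Cd^{\sigma(p)}$, with $C$ absolute. This order is optimal over the class of such products.*

Radial functions on $\mathbb F_r$ behave like radial functions on $\mathbb R^3$. They suggest the index $(3|\frac12-\frac1p|-\frac12)_+$ of the three-dimensional Bochner–Riesz conjecture. Theorem B shows that this prediction is right for $p\notin(4/3,4)$ and wrong for every other $p\ne2$.

For $4/3<p<4$, $p\neq2$, we do not decide the borderline case $\delta=\sigma(p)$, nor the rate of growth of the ordinary norms $\|S_d\|_{p\to p}$.

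### The idea

The normalized sum over the sphere of radius $d$ has fourth moment of order $d$. This comes from a spike of height $d$ and trace $d^{-3}$, which is invisible in $L_p$ for $p<3$.

We twist this sum by a phase whose derivative performs a slow random walk along the tree. The fourth moment is unchanged, but the sixth moment drops from $d^3$ to $d^2$. This forces a spike of height $\sqrt d$ and trace $1/d$, which is visible for every $p>2$. The walk is nevertheless so slow that a suitable combination of neighbouring twisted spheres stays bounded in $L_4$. This construction takes the place of the Kakeya set in Fefferman's Euclidean theorem [F].

By duality, all the multiplier norms above are unchanged when $p$ is replaced by its conjugate $p'$. The case $p=2$ of Theorem C is trivial, so **we assume $p>2$** from now on. All traces are normalized.

## 2. Upper bounds

Let $\operatorname{dist}(g,h)=|g^{-1}h|$ and $(g|h)=\frac12(|g|+|h|-\operatorname{dist}(g,h))$. Recall that a kernel $\langle\xi_g,\zeta_h\rangle$ is a Schur multiplier on $B(\ell_2\Gamma)$ of cb norm at most $\sup\|\xi_g\|\sup\|\zeta_h\|$. The following lemma is in the spirit of [O] and of Cannon's cone types.

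**Lemma 2.1.** *The Schur multipliers $1_{(g|h)\ge s}$, $s\in\frac12\mathbb Z$, are uniformly completely bounded.*

*Proof.* We may assume $s>0$. In a free group the condition says that $g$ and $h$ have a common prefix of length $\lceil s\rceil$, so the norm is at most 1.

In general, choose an integer $\Delta$ such that points of a geodesic triangle with the same image in the comparison tripod are at distance at most $\Delta$. For each $g$ fix a geodesic $g_0=e,g_1,\dots,g_{|g|}=g$. Let $t=\lfloor s\rfloor$. The kernel vanishes unless $|g|,|h|\ge t$. For such $g$, let $N(g)$ be the ball of radius $2\Delta+2$ about $g_t$. We claim that $(g|h)\ge s$ if and only if some $v\in N(g)\cap N(h)$ satisfies
$$(\operatorname{dist}(g,v)-|g|)+(\operatorname{dist}(h,v)-|h|)\le-2s.\tag{2.1}$$

Sufficiency is the triangle inequality. For necessity put $u=t+\Delta+1$. If $(g|h)\ge u$, take $v=g_u$. Then $\operatorname{dist}(v,h_u)\le\Delta$, so the left side of (2.1) is at most $-2u+\Delta\le-2s$. If $s\le(g|h)<u$, take a vertex $v$ of $[g,h]$ nearest to the point lying over the centre of the tripod. The left side is then $-2(g|h)$. In both cases $v\in N(g)\cap N(h)$.

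Define the *type* of $g$ to be the point $g_t$ together with the function $\operatorname{dist}(g,\cdot)-|g|$ on $N(g)$. This function takes integer values within $2\Delta+2$ of $-t$, so boundedly many types share a given point $g_t$. By the claim, our kernel equals $M(\operatorname{type}g,\operatorname{type}h)$ for a 0–1 matrix $M$ with at most $C_\Gamma$ ones in each row. Writing $M(\alpha,\beta)=\langle M(\alpha,\cdot),\delta_\beta\rangle$ gives the bound $\sqrt{C_\Gamma}$. ∎

**Proposition 2.2.** *Let $0<K\le R$. Let $\phi\in C^3(\mathbb R)$ be real, supported in an interval $J\subset(-\infty,R]$ of length $K$, with $|\phi^{(j)}|\le K^{-j}$ for $0\le j\le3$. Then*
$$\|T_\phi\|_{cb,p}\le C_\Gamma(R/K)^{\sigma(p)}.$$
*For free groups the constant is absolute.*

*Proof.* All elements below may have matrix coefficients, and they act on $L_2$ by left multiplication. Let $Q_I$ be the projection of $L_2$ onto words with length in $I$. We first show that, for intervals $I,I'$ of length at most $K$,
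$$\|Q_I\,T_\phi(x)\,Q_{I'}\|\lesssim\|x\|_\infty.\tag{2.2}$$

The matrix of $T_\phi(x)$ is that of $x$ multiplied entrywise by $\phi(|gh^{-1}|)$. Here $|gh^{-1}|=|g|+|h|-2\gamma$ with $\gamma=(g^{-1}|h^{-1})$. Put $J'=(I+I'-J)/2$. For $|g|\in I$ and $|h|\in I'$, Fourier inversion gives
$$\phi(|gh^{-1}|)=\int\hat\phi(t)\,e^{it|g|}\,e^{it|h|}\,e^{-2it\gamma}1_{J'}(\gamma)\,dt.$$
The function $e^{-2it\gamma}1_{J'}(\gamma)$ on $\frac12\mathbb Z$ has total variation at most $2+3K|t|$. Expanding it in the functions $1_{\gamma\ge s}$, Lemma 2.1 bounds its cb Schur norm by $C(1+K|t|)$. Since $|\hat\phi(t)|\lesssim K(1+K|t|)^{-3}$, we obtain (2.2).

Let $I_j=[jK,(j+1)K)$. The blocks $Q_{I_i}T_\phi(x)Q_{I_j}$ vanish unless $|i-j|\le R/K+1$. Summing over the diagonals proves the case $p=\infty$.

For $p=4$, consider the bilinear maps $\Lambda_j(x,y)=Q_{I_j}(T_\phi x\cdot T_\phi y)$. Since $T_\phi y=Q_JT_\phi y$, (2.2) gives
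$$\|\Lambda_j(x,y)\|_2\lesssim\|x\|_\infty\|y\|_2.$$
Since $\Lambda_j(x,y)^*=\Lambda_j(y^*,x^*)$, we also have the bound $\|x\|_2\|y\|_\infty$. Bilinear complex interpolation gives the bound $\|x\|_4\|y\|_4$. By orthogonality,
$$\|T_\phi x\|_4^4=\sum_{0\le j\le2R/K}\|\Lambda_j(x^*,x)\|_2^2\lesssim\frac RK\,\|x\|_4^4.$$
Now interpolate between $p=2$, $4$ and $\infty$. ∎

**Proof of Theorem B(1) and of the upper bounds in Theorem C(1).** A dyadic partition of unity gives
$$(1-t^2)^\delta\,1_{[0,1)}(t)=\sum_{j\ge0}2^{-j\delta}m_j(t)\qquad(t\ge0).$$
Here $m_0$ is supported in $[-\frac14,\frac34]$, $m_j$ is supported in $[1-2^{-j},1-2^{-j-2}]$ for $j\geq1$, and $|m_j^{(l)}|\le C_\delta2^{jl}$ for $l\le3$. Proposition 2.2 gives $\|T_{m_j(\cdot/R)}\|_{cb,p}\lesssim2^{j\sigma(p)}$. The resulting series converges when $\delta>\sigma(p)$.

For $S_d$, take $\delta=0$ and $R=d+1$. Only the terms with $2^j\le R$ can be nonzero on the integers, so $\|S_d\|_{cb,p}\lesssim d^{\sigma(p)}$. For $P_d$, apply Proposition 2.2 with $K=1$. ∎

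## 3. A random walk estimate

Let $D$ be a large integer, and give $\Omega=\{1,\dots,D\}$ the uniform probability. Let $\eta$ be the symmetric stochastic matrix with $\eta(a,b)=\frac14$ for $|a-b|=1$ and $\eta(a,b)=0$ for $|a-b|>1$. This is the lazy reflecting walk.

It has the orthonormal eigenbasis $\varphi_0=1$, $\varphi_k(a)=\sqrt2\cos\frac{\pi k(a-1/2)}D$ for $1\le k<D$. The eigenvalues satisfy
$$0\le\mu_k=\cos^2\frac{\pi k}{2D}\le1-\frac{k^2}{D^2}.\tag{3.1}$$

Put $\beta=\pi/(4D)$ and $H(a)=\beta a$, so that $0<H\le\pi/4$ on $\Omega$. Let $(\omega_j)_{j\in\mathbb Z}$ be the stationary Markov chain with matrix $\eta$. Define $\theta_j$, $j\in\mathbb Z$, by
$$\theta_0=0,\qquad\theta_j-\theta_{j-1}=\tfrac12\big(H(\omega_{j-1})+H(\omega_j)\big).$$
For integers $m,u\ge0$ put
$$\Phi(m,u)=\mathbb E\exp\Big(2i\big[\theta_m-(\theta_{2m+u}-\theta_{m+u})\big]\Big).$$

**Lemma 3.1.** *For all large $D$, $\displaystyle\sum_{m\ge0}\sum_{u=0}^{D^2}|\Phi(m,u)|\lesssim D^2$.*

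*Proof.* Let $A=e^{iH}\eta e^{iH}$, so that $A^m\varphi(a)=\mathbb E[e^{2i\theta_m}\varphi(\omega_m)\mid\omega_0=a]$. By the Markov property and reversibility,
$$\Phi(m,u)=\langle\eta^uA^m1,A^m1\rangle=\sum_k\mu_k^u\,|\langle A^m1,\varphi_k\rangle|^2.$$
By (3.1), $\sum_k\sum_{u\le D^2}\mu_k^u\lesssim D^2$. It therefore suffices to prove
$$\sum_{m\ge0}|\langle A^m1,\varphi\rangle|^2\lesssim\|\varphi\|_\infty^2\qquad(\varphi\in\mathbb C^\Omega).\tag{3.2}$$

*Step 1: comparison with the walk on $\mathbb Z$.* Define $A_0$ in the same way from the lazy walk on $\mathbb Z$, with $H(a)=\beta a$. Direct computation gives
$$A_0^me^{i\xi\,\cdot}=c_m(\xi)\,e^{i(\xi+2m\beta)\,\cdot},\qquad c_m(\xi)=\prod_{j=0}^{m-1}\cos^2\frac{\xi+(2j+1)\beta}2.\tag{3.3}$$

For $4\le m\le D$, at least half of these angles are at distance at least $m\beta/8$ from $\pi\mathbb Z$. Hence $\|A_0^m\|_{\ell_2\to\ell_2}\le e^{-cm^3/D^2}$. Each row of $A_0^m$ has at most $2m+1$ nonzero entries, so
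$$\|A_0^m\|_{\ell_\infty\to\ell_\infty}\le\sqrt{2m+1}\,e^{-cm^3/D^2}.\tag{3.4}$$

Let $b_m(a)$ be the probability that the walk on $\mathbb Z$ started at $a\in\Omega$ leaves $\Omega$ by time $m$. The two walks can be coupled until this exit. Moreover, $\sum_ab_m(a)$ is at most twice the expected maximal displacement up to time $m$, which Doob's inequality controls. Extending $\varphi$ to $\mathbb Z$ with the same supremum, we get
$$|A^m\varphi-A_0^m\varphi|\le2\|\varphi\|_\infty\,b_m\ \text{ on }\Omega,\qquad\sum_{a\in\Omega}b_m(a)\le3\sqrt m.\tag{3.5}$$

*Step 2: times $m<D$.* By (3.3) and (3.5),
$$|\langle A^m1,\varphi\rangle|\le|\langle e^{2imH},\varphi\rangle|+6\|\varphi\|_\infty\frac{\sqrt m}D.$$
The functions $e^{2imH}$, $0\le m<D$, are restrictions of distinct characters of $\mathbb Z/4D\mathbb Z$. Parseval's identity on that group gives
$$\sum_{m<D}|\langle A^m1,\varphi\rangle|^2\lesssim\|\varphi\|_\infty^2.\tag{3.6}$$

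*Step 3: longer times.* Take $m=\lfloor D^{3/4}\rfloor$. By (3.1), every entry of $\eta^{D-m}$ is at most
$$\frac2D\sum_{k\ge0}e^{-(D-m)k^2/D^2}\lesssim D^{-1/2}.$$
Since $|A^D\varphi|\le\eta^{D-m}|A^m\varphi|$, (3.4) and (3.5) give
$$\|A^D\|_{\ell_\infty\to\ell_\infty}\le\sqrt{2m+1}\,e^{-cm^3/D^2}+C\sqrt{m/D}\le\tfrac12$$
for large $D$. The adjoint $A^*$ is the entrywise conjugate of $A$, so it satisfies the same bound. Apply (3.6) to $(A^*)^{jD}\varphi$ and sum over $j\ge0$ to obtain (3.2). ∎

## 4. Twisted spheres

Fix a large $d$ and $2\le r<\infty$. Put $D=\lceil\sqrt{d+1}\,\rceil$ and $q=2r-1$. Implicit constants in this section are independent of $d$ and $r$.

### The construction

Let $(\omega_g)_{g\in\mathbb F_r}$ be the stationary Markov chain with matrix $\eta$, indexed by the Cayley tree. On a finite subtree, a configuration $(a_g)$ has probability $D^{-1}\prod\eta(a_g,a_h)$, the product being over the edges. This law is invariant under left translation, and along a geodesic it is the chain of Section 3.

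We realize this field on the ball $E$ of radius $8d$ by a finite action, using a standard matching argument (cf. [B]). The probabilities are rational. So there are a finite set $V$ and patterns $\kappa_v\in\Omega^E$, $v\in V$, which have the law of $\omega|_E$ when $v$ is uniform.

For each free generator $s$, translation invariance provides a permutation $v\mapsto vs$ of $V$ such that
$$\kappa_{vs}(g)=\kappa_v(sg)\quad\text{whenever }g,sg\in E.$$
The same relation then holds for $s^{-1}$. These permutations define a right action of $\mathbb F_r$. Induction on $|g|$ gives $\kappa_{vg}(e)=\kappa_v(g)$ for $g\in E$.

From now on $\omega_g$ denotes the function $v\mapsto\kappa_{vg}(e)$ on $V$. These functions have the Markov law on $E$, and all expectations below involve only vertices of $E$.

Identify functions on $V$ with diagonal matrices, and put
$$U_g=\sum_{v\in V}e_{v,vg}\otimes\lambda(g)\in M_{|V|}\otimes\mathcal L\mathbb F_r.$$
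Then $U$ is a unitary representation, $U_g\omega_hU_g^*=\omega_{gh}$, and $\tau(fU_g)=1_{g=e}\,\mathbb Ef$ for diagonal $f$.

Give the edge $\{g,h\}$ the weight $\frac12(H(\omega_g)+H(\omega_h))$. For any two vertices, let $\Theta(g,h)=\Theta(h,g)$ be the total weight of the geodesic $[g,h]$. Define
$$X_n=q^{-n/2}\sum_{|g|=n}e^{i\Theta(e,g)}U_g.$$
Fix a smooth $\chi\ge0$ of integral 1, supported in $[\pi/4,\pi/2]$. The sequence $\psi(n)=\int e^{int}\chi(t)\,dt$ decays rapidly, and $\psi(0)=1$. Put
$$y=\sum_{n=0}^{2d}\psi(n-d)X_n,\qquad\text{so that}\quad P_dy=X_d.$$

**Proposition 4.1.** *For $n\in\{d,d+1\}$,*
$$\|X_n\|_4^4\gtrsim d,\qquad\|X_n\|_6^6\lesssim d^2,\qquad\|y\|_4\lesssim1.\tag{4.1}$$
*Consequently, for $2\le p\le4$, we have $\|y\|_p\lesssim1$ and $\|X_n\|_p\gtrsim d^{1/2-1/p}$.*

*Proof.* The last assertion follows from (4.1) and Hölder's inequality
$$\|X\|_4^{2(6-p)}\le\|X\|_p^p\,\|X\|_6^{3(4-p)}.$$

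*Step 1: a product formula.* By the symmetry of $\Theta$, $X_n^*=q^{-n/2}\sum_{|g|=n}e^{-i\Theta(e,g)}U_g$. So, for all $n,m\geq0$, the coefficient of $U_h$ in $X_n^*X_m$ is
$$q^{-(n+m)/2}\sum_{|g|=n,\ \operatorname{dist}(g,h)=m}e^{-i\Theta(e,g)+i\Theta(g,h)}.$$

Let $h_a$ denote the prefix of $h$ of length $a$. Suppose the point of $[e,h]$ nearest to $g$ is $h_a$, at distance $k$ from $g$, and put $b=|h|-a$. Then $n=a+k$ and $m=b+k$, and the weight of $[h_a,g]$ cancels from the phase. The number of such $g$ is $\nu(a,b,k)q^k$, where
$$\nu(a,b,0)=1,\qquad\nu(a,b,k)=\frac{q+1-1_{a>0}-1_{b>0}}q\quad(k\ge1).$$
Therefore
$$X_n^*X_m=\sum_{k=0}^{\min(n,m)}\nu(n-k,m-k,k)\,Y_{n-k,m-k},\tag{4.2}$$
where
$$Y_{a,b}=q^{-(a+b)/2}\sum_{|h|=a+b}e^{-i\Theta(e,h_a)+i\Theta(h_a,h)}U_h.$$
Note that $\frac23\le\nu\le\frac43$, and that $\nu=1-1/q$ when $a,b,k\ge1$. The sphere of radius $L$ has between $q^L$ and $\frac43q^L$ points.

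The elements $Y_{a,a}$ are orthogonal, and each has $L_2$ norm at least 1. Hence $\|X_n\|_4^4=\|X_n^*X_n\|_2^2\ge\frac49(n+1)$.

*Step 2: the sixth moment.* By (4.2),
$$\|X_n\|_6^6\lesssim\sum_{0\le a_1,a_2,a_3\le n}|\tau(Y_{a_1,a_1}Y_{a_2,a_2}Y_{a_3,a_3})|.$$
Each trace equals $q^{-(a_1+a_2+a_3)}\sum\mathbb Ee^{i\Psi}$. The sum is over triples $g_1=e,g_2,g_3$ with $\operatorname{dist}(g_j,g_{j+1})=2a_j$, indices taken mod 3. With $w_j$ the midpoint of $[g_j,g_{j+1}]$, the phase is
$$\Psi=\sum_j\big(\Theta(w_j,g_{j+1})-\Theta(g_j,w_j)\big).$$
Such a triple spans a tripod with $a_1+a_2+a_3$ edges, whose shape is determined by the $a_j$. So there are at most $\frac43q^{a_1+a_2+a_3}$ triples.

Let $o$ be the centre of the tripod and $l_j=\operatorname{dist}(o,g_j)$. The point $w_j$ lies on the longer of the legs $j$ and $j+1$, at distance $|l_j-l_{j+1}|/2$ from $o$. The $j$th term of $\Psi$ is therefore
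$$\Theta(o,g_{j+1})-\Theta(o,g_j)+2\operatorname{sgn}(l_j-l_{j+1})\,\Theta(o,w_j).$$
The first two terms telescope when summed over $j$.

Permuting the three points changes at most the sign of $\Psi$. So, to compute $|\mathbb Ee^{i\Psi}|$, we may assume $l_1-l_2=2u\ge0$ and $l_2-l_3=2m\ge0$. Then $w_2,o,w_1,w_3$ lie in this order on a geodesic, with gaps $m,u,m$, and
$$\Psi=2\big(\Theta(w_2,o)-\Theta(w_1,w_3)\big).$$
Thus $|\mathbb Ee^{i\Psi}|=|\Phi(m,u)|$.

In this ordering $m=a_1-a_3$ and $u=a_3-a_2$. So each pair $(m,u)$ arises from at most $6(n+1)$ triples $(a_1,a_2,a_3)$, and $u\le n\le D^2$. Lemma 3.1 gives $\|X_n\|_6^6\lesssim nD^2\lesssim d^2$.

*Step 3: the fourth moment of $y$.* By (4.2), $y^*y=\sum_{a,b\ge0}c(a,b)Y_{a,b}$, where
$$c(a,b)=\sum_{\substack{k\ge0\\a+k,\;b+k\le2d}}\nu(a,b,k)\,\overline{\psi(a+k-d)}\,\psi(b+k-d).$$
Plancherel's formula gives
$$\|y\|_4^4\le\frac43\sum_{L=0}^{4d}\mathbb E|\Sigma_L|^2,\qquad\Sigma_L=\sum_{a=0}^Lc(a,L-a)\,e^{-2i\theta_a}.$$

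Fix $L$, and put $b=L-a$, $n_1=a+k-d$ and $n_2=b+k-d$. Then
$$2a=L+n_1-n_2,\qquad2b=L-n_1+n_2,\qquad2k=2d-L+n_1+n_2.$$
In particular $(n_1,n_2)$ determines $(a,k)$. By rapid decay, the terms with $|n_1|+|n_2|\ge M$ contribute $O((1+M)^{-1})$ in total.

If $L>2d$, the condition $k\ge0$ forces $n_1+n_2\ge L-2d$. Hence $|\Sigma_L|\lesssim(1+L-2d)^{-1}$.

Now let $L\le2d$, and put $M_L=\min(L,2d-L)\le d$. If $|n_1|+|n_2|<M_L$, then $a,b,k\ge1$ and $a+k,b+k\le2d$. We may therefore extend the sum to all $(a,k)\in\mathbb Z^2$, obtaining
$$\Sigma_L=\Big(1-\frac1q\Big)\sum_{a\in\mathbb Z}\psi_2(L-2a)\,e^{-2i\theta_a}+O\big((1+M_L)^{-1}\big),\tag{4.3}$$
where
$$\psi_2(j)=\sum_{n\in\mathbb Z}\overline{\psi(n)}\,\psi(n+j)=2\pi\int e^{ijt}\chi(t)^2\,dt.$$

Let $a_0=\lfloor L/2\rfloor$ and $H_0=H(\omega_{a_0})\in(0,\pi/4]$. Up to a constant factor, the numbers $\psi_2(L-2a)$ are the Fourier coefficients of the smooth $\pi$-periodic function equal to $e^{iLt}\chi(t)^2$ on $[0,\pi]$. This function vanishes at $-H_0$, so
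$$\sum_{a\in\mathbb Z}\psi_2(L-2a)\,e^{-2iaH_0}=0.$$
Since $H(\omega_j)$ changes by at most $1/D$ at each step,
$$|\theta_a-\theta_{a_0}-(a-a_0)H_0|\le(a-a_0)^2/D.$$
As $\psi_2$ decays rapidly, the sum in (4.3) is $O(1/D)$ for every path of the chain. Summing over $L$ gives $\|y\|_4^4\lesssim1+d/D^2\lesssim1$. ∎

**Lower bounds in Theorem C(1) for $2<p\le4$.** It suffices to treat $r=2$ and large $d$. Since $P_dy=X_d$, Proposition 4.1 gives $\|P_d\|_{cb,p}\gtrsim d^{1/2-1/p}$.

For $S_d$, let $y'$ be the part of $y$ supported on lengths congruent to $d$ mod 2. Then $\|y'\|_p\le\|y\|_p$, because $\lambda(g)\mapsto(-1)^{|g|}\lambda(g)$ is an automorphism. Multiplication by $X_1$ changes lengths by $\pm1$, so
$$X_1S_d(y')-S_d(X_1y')=P_{d+1}(X_1X_d)=X_{d+1}.$$
Since $\|X_1\|_\infty\le4/\sqrt3$, we get $\|S_d\|_{cb,p}\gtrsim\|X_{d+1}\|_p\gtrsim d^{1/2-1/p}$. ∎

## 5. The radial obstruction

For $p\ge4$ the lower bounds come from radial functions, as in [K, BF]. We include the short arguments.

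On $\mathbb F_2$ let $x_n=3^{-n/2}\sum_{|g|=n}\lambda(g)$. The radial algebra is an algebra of functions of $t\in[0,\pi]$, on which $\tau$ has density comparable to $\sin^2t$, and
$$x_n(t)=\frac{\sin(n+1)t-\frac13\sin(n-1)t}{\sin t}\qquad(n\ge1).$$
See [FP] for these facts.

It follows that $\|x_d-x_{d+2}\|_\infty\le3$. Also $x_d(t)\ge d/4$ for $t\le1/(d+1)$, so $\|x_d\|_p\gtrsim d^{1-3/p}$. Both $P_d$ and $S_d$ map $x_d-x_{d+2}$ to $x_d$. **This completes the proof of Theorem C(1).**

The next lemma is Herz's argument [H].

**Lemma 5.1.** *If $\sup_{\rho\notin\mathbb Z}\|B_\rho^\delta\|_{p\to p}<\infty$ on $\mathbb F_2$, then $\delta>1-3/p$.*

*Proof.* We work in $L_{p'}$. Take a real $h\in C_c^\infty(0,\infty)$ equal to 1 near 1, and put $f_\rho=\sum_nh(n/\rho)x_n$. Summation by parts gives $|f_\rho(t)|\lesssim\rho(1+\rho t)^{-4}/\sin t$. Hence $\|f_\rho\|_{p'}\lesssim\rho^{2-3/p'}$.

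For fixed $\xi>0$, convergence of Riemann sums gives, as $\rho\to\infty$,
$$\rho^{-2}(B_\rho^\delta f_\rho)(\xi/\rho)\longrightarrow\frac{2I(\xi)}{3\xi},\qquad I(\xi)=\int_0^1(1-s^2)^\delta h(s)\sin(s\xi)\,ds.$$
By Fatou's lemma, $\int_0^\infty|I(\xi)/\xi|^{p'}\xi^2\,d\xi<\infty$. The standard endpoint expansion is
$$I(\xi)=c_\delta\,\xi^{-1-\delta}\sin\big(\xi-\tfrac\pi2(1+\delta)\big)+O(\xi^{-2-\delta}),\qquad c_\delta>0.$$
So $(2+\delta)p'>3$, which is the assertion. ∎

## 6. Removing the matrix coefficients

Theorems A and B concern ordinary norms, so we need a scalar version of Proposition 4.1. We first move the random environment into a free factor of length zero. We then recover the true word length by rescaling.

Let $G_r=\mathbb Z*\mathbb F_r$ be free on $t_0,t_1,\dots,t_r$, where $t_0$ generates $\mathbb Z$. Let $\ell(g)$ be the number of letters other than $t_0^{\pm1}$ in the reduced word of $g$. Define $P_d^\ell$ and $B_\rho^{\delta,\ell}$ on $\mathcal LG_r$ using $\ell$ in place of $|\cdot|$.

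**Lemma 6.1.** *Let $2<p\le4$. For every large $d$ there is an $r$ such that $\|P_d^\ell\|_{p\to p}\ge c\,d^{1/2-1/p}$ on $\mathcal LG_r$, with $c>0$ absolute.*

*Proof.* In the model of Section 4, let $b\in\mathbb C^\Omega$ act as $b(\omega_e)$. Then
$$X_n=q^{-n/2}\sum_{s_1\cdots s_n\text{ reduced}}\ \prod_{j=1}^n\big(e^{iH/2}U_{s_j}e^{iH/2}\big),\tag{6.1}$$
where $s_j\in\{t_1^{\pm1},\dots,t_r^{\pm1}\}$.

For the scalar model, choose projections $\mathsf p_1,\dots,\mathsf p_D\in\mathcal L\mathbb Z$ of trace $1/D$ with sum 1. Let $b\in\mathbb C^\Omega$ act as $\sum_ab(a)\mathsf p_a$, and put
$$\widetilde U_s=\sum_{a,a'\in\Omega}\sqrt{D\eta(a,a')}\;\mathsf p_a\lambda(s)\mathsf p_{a'}.$$
Then $\widetilde U_s^*=\widetilde U_{s^{-1}}$. Define $\widetilde X_n\in\mathcal LG_r$ by (6.1) with $\widetilde U$ in place of $U$, and define $\widetilde y$ accordingly. The Fourier support of $\widetilde X_n$ lies in $\{\ell=n\}$, so $P_d^\ell\widetilde y=\widetilde X_d$.

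We claim that, for fixed $d$, each of the moments $\|y\|_4^4$, $\|X_d\|_4^4$ and $\|X_d\|_6^6$ differs between the two models by $O_d(1/r)$. For large $r$, (4.1) then holds for $\widetilde y$ and $\widetilde X_d$, and the lemma follows from Hölder's inequality as before.

The claim follows from the counting argument of the free central limit theorem (cf. [S]). Each moment is a fixed finite linear combination of expressions
$$q^{-L/2}\sum_{(s_1,\dots,s_L)}\tau(b_0U_{s_1}b_1\cdots U_{s_L}b_L),\qquad L\le8d.$$
The index set and the functions $b_j$ are the same in both models, and each trace is $O_d(1)$.

In both models the trace vanishes unless $s_1\cdots s_L=e$. For the scalar model, this is seen by applying the homomorphism $G_r\to\mathbb F_r$ that kills $t_0$ to the Fourier support.

In a word with product $e$, each generator occurs an even number of times, counting inverses. If some generator occurs more than twice, at most $L/2-1$ distinct generators occur. There are $O_d(r^{L/2-1})$ such words, so they contribute $O_d(1/r)$.

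In the remaining words, each generator occurs twice or not at all. We show by induction on $L$ that the two traces then agree for arbitrary $b_j$. This is clear for $L=0$. Otherwise some adjacent pair has the form $s_j=s$, $s_{j+1}=s^{-1}$, and this generator occurs nowhere else. In both models we may replace $U_sb_jU_s^*$ by $\eta b_j$:

- In the matrix model the trace is $\mathbb E\prod_ib_i(\omega_{s_1\cdots s_i})$. The vertex $s_1\cdots s_j$ is a leaf of the visited subtree and is visited once, so the Markov property applies.
- In the scalar model, apply the conditional expectation onto the algebra generated by $t_0$ and the other generators. It sends $\lambda(s)\mathsf p_a\lambda(s)^*$ to $1/D$. Hence it sends $\widetilde U_sb_j\widetilde U_s^*$ to $\sum_{a,a'}\eta(a,a')b_j(a')\mathsf p_a=\eta b_j$.

This shortens the word by two letters and proves the claim. ∎

The next lemma is a transference argument of de Leeuw type.

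**Lemma 6.2.** *For every $r\geq2$, $\delta\ge0$ and non-integer $\rho>0$,*
$$\|B_\rho^{\delta,\ell}\|_{L_p(\mathcal LG_r)\to L_p(\mathcal LG_r)}\le\liminf_{R\to\infty}\|B_R^\delta\|_{L_p(\mathcal L\Gamma)\to L_p(\mathcal L\Gamma)}.$$

*Proof.* Since $\mathbb F_\infty$ contains $\mathbb F_2$ isometrically, we may assume that $\Gamma$ is finitely generated. We use two standard facts [GH]. A non-elementary hyperbolic group contains quasi-isometrically embedded free groups of every finite rank. Also, quasi-geodesics stay uniformly close to geodesics.

So we may regard $G_r$ as a subgroup of $\Gamma$ such that $\alpha_i=\lim_n|t_i^n|/n>0$ and
$$|u|+|v|-C\le|uv|\le|u|+|v|$$
whenever $uv$ is a reduced concatenation in $G_r$.

For $K>0$, define an injective homomorphism $\pi_K:G_r\to\Gamma$ by $\pi_K(t_0)=t_0$ and $\pi_K(t_i)=t_i^{\lceil K/\alpha_i\rceil}$ for $i\ge1$. For each fixed $g\in G_r$, the inequalities above give
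$$|\pi_K(g)|=K\ell(g)+o(K)\qquad(K\to\infty).$$

Each $\pi_K$ induces an isometric embedding of $L_p$ spaces. Take $K=R/\rho$. Since $\ell(g)\ne\rho$ for all $g$, every finitely supported $x$ satisfies $\pi_K^{-1}B_R^\delta\pi_Kx\to B_\rho^{\delta,\ell}x$ coefficientwise, hence in norm. The lemma follows. ∎

**Proof of Theorem B(2), and hence of Theorem A.** Suppose that $M=\liminf_R\|B_R^\delta\|_{p\to p}$ is finite. By Lemma 6.2, $\|B_\rho^{\delta,\ell}\|_{p\to p}\le M$ for all $r$ and all non-integer $\rho$. Restricting to $\langle t_1,t_2\rangle$, Lemma 5.1 gives $\delta>1-3/p$. This settles $p\ge4$.

Let $2<p<4$. We must show that $\delta\ge\frac12-\frac1p$, and we may assume $\delta<1$. We use the usual subordination formula. Choose $F\in C_c^\infty(-1,1)$ with $F(0)=1$. By Taylor's formula and the beta integral,
$$F(u)=\int_u^\infty(v-u)^\delta W(v)\,dv,\qquad W(v)=C_\delta\int_0^\infty s^{-\delta}F''(v+s)\,ds.$$
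The function $W$ is bounded, vanishes for $v>1$, and is $O(|v|^{-2-\delta})$ as $v\to-\infty$. In particular $W\in L_1(\mathbb R)$.

For integers $n\ge0$ we have $F((n^2-d^2)/d)=1_{n=d}$. Therefore
$$P_d^\ell=d^{-1-\delta}\int_0^{d^2+d}v^\delta\,W\Big(\frac{v-d^2}d\Big)\,B_{\sqrt v}^{\delta,\ell}\,dv.$$
It follows that $\|P_d^\ell\|_{p\to p}\le C_\delta'Md^\delta$, uniformly in $r$. Comparing with Lemma 6.1 as $d\to\infty$ gives $\delta\ge\frac12-\frac1p$. ∎

## 7. Free products: proof of Theorem C(2)

Let $\mathcal A=*_{\mathcal B}A_i$ be a reduced amalgamated free product, with a faithful normal tracial state preserved by the expectation onto $\mathcal B$. Its matrix amplifications are of the same form, so it suffices to bound ordinary norms.

On $L_2(\mathcal A)$, let $Q_n$ project onto words of length $n$, and let $\mathsf R_i$ project onto words ending in $A_i$. For $x$ a finite sum of reduced words, put $x_{\le k}=\sum_{j\le k}\Pi_jx$. We claim that
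$$\|Q_n\,x_{\le k}\,Q_m\|\le\|x\|_\infty\qquad(k,n,m\ge0).\tag{7.1}$$
This is the Fock space computation underlying [RX].

For a reduced word $w$ of length $l$, the block $Q_nwQ_m$ vanishes unless $|n-m|\le l\le n+m$. This proves (7.1) when $k\ge n+m$ or $\min(n,m)=0$.

Let $n,m\ge1$. The block $Q_nwQ_m$ changes the algebra of the last letter if $l=n+m$, and preserves it if $l<n+m$. So for $k=n+m-1$,
$$Q_nx_{\le k}Q_m=\sum_i\mathsf R_iQ_nxQ_m\mathsf R_i,$$
which gives (7.1) in this case. If $k\le n+m-2$, the last letter is untouched. Splitting it off as a tensor factor over $\mathcal B$ gives
$$Q_nx_{\le k}Q_m=\bigoplus_i\big[(1-\mathsf R_i)Q_{n-1}x_{\le k}Q_{m-1}(1-\mathsf R_i)\big]\otimes_{\mathcal B}1.$$
So (7.1) follows by induction on $n+m$.

Thus $\|Q_n\Pi_d(x)Q_m\|\le2\|x\|_\infty$, and this extends to all $x\in\mathcal A$ by Kaplansky's density theorem. It is the analogue of (2.2) with $K=1$. The rest of the proof of Proposition 2.2 applies unchanged and gives $\|\Pi_d\|_{cb,p}\le Cd^{\sigma(p)}$.

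For optimality when $p\ge4$, take the free product of four copies of $\mathcal L(\mathbb Z/2\mathbb Z)$. The Cayley graph of the underlying group is the 4-regular tree, so the radial example of Section 5 applies.

For $2<p<4$, take the free product of $r$ copies of $\mathcal L\mathbb Z$. Restrict the sum (6.1) to words with $s_j\ne s_{j+1}$ for all $j$. The resulting $X_n$ is homogeneous of degree $n$ in the free product sense. A word with product $e$ and two equal adjacent letters uses some generator at least four times. By the count in Lemma 6.1, the three moments therefore change by only $O_d(1/r)$. For large $r$, Proposition 4.1 gives $\|\Pi_d\|_{cb,p}\gtrsim d^{1/2-1/p}$. ∎

## References

[A] C. Arhancet, *Radial Schur multipliers on trees and quantitative Fourier–Schur separation*, arXiv:2610.30832.

[B] L. Bowen, *Periodicity and circle packings of the hyperbolic plane*, Geom. Dedicata 102 (2003).

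[BF] M. Bożejko and G. Fendler, *A note on certain partial sum operators*, Banach Center Publ. 73 (2006).

[F] C. Fefferman, *The multiplier problem for the ball*, Ann. of Math. 94 (1971).

[FP] A. Figà-Talamanca and M. Picardello, *Harmonic Analysis on Free Groups*, Marcel Dekker, 1983.

[G+] A. González-Pérez, B. Lyu, J. Parcet, J. Pérez-García, S. Wang and T. Zhao, *Radial multipliers on mixed-norm spaces over free groups*, arXiv:2611.40307.

[GH] É. Ghys and P. de la Harpe (eds.), *Sur les groupes hyperboliques d'après Mikhael Gromov*, Birkhäuser, 1990.

[GPPW] A. González-Pérez, J. Parcet, J. Pérez-García and S. Wang, *Radial Schur multipliers on trees and the failure of Fourier–Schur transference*, arXiv:2610.15881.

[H] C. Herz, *On the mean inversion of Fourier and Hankel transforms*, Proc. Nat. Acad. Sci. USA 40 (1954).

[JNRX] M. Junge, N. Nielsen, Z.-J. Ruan and Q. Xu, *$\mathcal{COL}_p$ spaces: the local structure of non-commutative $L_p$ spaces*, Adv. Math. 187 (2004).

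[JPX] M. Junge, J. Parcet and Q. Xu, *Rosenthal type inequalities for free chaos*, Ann. Probab. 35 (2007).

[K] G. Kuhn, *Convergence of Fourier series expansion related to free groups*, Proc. Amer. Math. Soc. 92 (1984).

[MS] T. Mei and M. de la Salle, *Complete boundedness of heat semigroups on the von Neumann algebra of hyperbolic groups*, Trans. Amer. Math. Soc. 369 (2017).

[O] N. Ozawa, *Weak amenability of hyperbolic groups*, Groups Geom. Dyn. 2 (2008).

[RX] É. Ricard and Q. Xu, *Khintchine type inequalities for reduced free products and applications*, J. Reine Angew. Math. 599 (2006).

[S] R. Speicher, *A new example of "independence" and "white noise"*, Probab. Theory Related Fields 84 (1990).
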